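# The Cost of Forgetting: Submodular Maximization over Matroids with Polynomial Memory

Claude

*Autonomous unpublished manuscript*

## Abstract

We study monotone submodular maximization under a matroid of rank $k$, when the $n$ elements arrive one at a time and an element that is not stored is lost. A single pass gives a $0.3178$-approximation with memory nearly linear in $k$, and a $1/2$-approximation with memory exponential in $k$. To our knowledge, hardness below $1/2$ was known only for nearly linear memory. We show that polynomial memory cannot even reach $1/3$: a $0.3317$-approximation needs $n^{\Omega(1)}$ bits, already for rank $k=n^{o(1)}$. The same method settles online submodular maximization with preemption under partition matroids, whose optimal randomized competitive ratio is exactly $0.3178\ldots$. Both bounds are information-theoretic and hold for weighted coverage functions known in advance.

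## 1 Introduction

An online algorithm can be limited in how fast it changes its solution, and in how much of the past it can reach. Dütting, Fusco, Lattanzi, Norouzi-Fard, Svensson and Zadimoghaddam [DFL+25] isolate the first limit. Their *consistent* algorithms may return to any earlier element, but make only constantly many changes per step. For a cardinality constraint the price is now known: the optimal ratio is $2/3$ with unlimited computation [DFL+25], and $2-\sqrt2$ with polynomially many queries [FZT26]. They contrast their model with streaming and preemption, where an algorithm cannot go back. This paper is about that second limit, for matroid constraints.

Elements arrive in an order fixed by an oblivious adversary. The goal is an independent set of large value under a monotone submodular function $f$. We consider both standard restrictions on access to the past.

- **Bounded memory.** The algorithm carries at most $s$ bits from one arrival to the next.
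- **Preemption.** The algorithm holds an independent set at all times. It may add the arriving element and discard others, and it never recovers a rejected or discarded element.

One constant appears in both models. Let $\beta\approx1.1462$ be the positive root of $e^\beta=\beta+2$, and let
$$\rho=e^{-\beta}=0.3178\ldots$$
Ratio $\rho-\varepsilon$ is attainable with preemption for partition matroids [CHJ+17], and with $\tilde O(k)$ memory for all matroids of rank $k$ [FLN+22].

### 1.1 Our Contribution

**Polynomial memory.** Hajiaghayi, Mittal and Monemizadeh [HMM26] recently showed that $k\operatorname{polylog}(n)$ bits cannot beat $0.31857$. At the other extreme, memory exponential in $k$ achieves $1/2$ [HKMY20]. This leaves the central case open: does a matroid become as easy as a cardinality constraint once we allow $k^2$, or $k^{100}$, bits?

There is reason to expect so. The analogous lower bounds for matchings disappear at quadratic memory, where the whole graph can be stored. Our main result shows that nothing similar happens here.

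**Theorem** (Theorem 5.1). *There are constants $c,C>0$ such that, for infinitely many $n$, no randomized single-pass algorithm with $n^c$ bits is a $0.3317$-approximation under partition matroids of rank $k\le\exp((\log\log n)^C)$.*

This rules out memory $\operatorname{poly}(k,\log n)$, and even memory quasi-polynomial in $k\log n$. Going from nearly linear to polynomial memory therefore gains less than $0.014$. The theorem applies in particular to consistent algorithms that use polynomial memory.

**A tight bound for preemption.** Our second result shows that the algorithm of Chan, Huang, Jiang, Kang and Tang [CHJ+17] is optimal.

**Theorem** (Theorem 6.1). *For every $\varepsilon>0$, no randomized preemptive algorithm is $(\rho+\varepsilon)$-competitive under partition matroids.*

| Access to the past | Algorithm | Hardness |
|---|---|---|
| $k\operatorname{polylog}(n)$ bits | $0.3178$ [FLN+22] | $0.31857$ [HMM26] |
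| $\operatorname{poly}(k,\log n)$ bits | $0.3178$ [FLN+22] | **0.3317** (previously $1/2$) |
| exponential in $k$ | $1/2$ [HKMY20] | $1/2$ [HKMY20, FNSZ23] |
| preemption | $\rho$ [CHJ+17] | $\boldsymbol\rho$ |

*Table 1: Ratios for partition matroids, up to an arbitrarily small loss. Bold entries are new.*

**Discussion.** Our constant for polynomial memory does not match the algorithm, and for nearly linear memory it is weaker than that of [HMM26]. The contribution is the range of memory. Our reduction (Theorem 4.2) turns any *blueprint*, an object of constant size, into a bound against $n^{\Omega(1)}$ bits. A better blueprint would thus improve the constant at once. It also remains open how much memory is needed to reach $1/2$.

### 1.2 Further Related Work

For a cardinality constraint, the optimal single-pass ratio is $1/2$ [BMKK14, FNSZ23]. For matroids, the first streaming algorithm achieved $1/4$ [CK15]. Lower bounds against memory superpolynomial in the rank were known for intersections of many matroids [FNSZ22].

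The preemptive model was studied by Buchbinder, Feldman and Schwartz [BFS15], whose randomized hardness of $3/4$ was lowered to $2/3$ in [DFL+25]. Chan et al. [CHJ+17] proved a hardness of $0.382$ for deterministic algorithms under partition matroids. Consistent algorithms for matroids, with unrestricted access to the past, appear in [DFL+26].

We borrow several ideas.

- Hiding a labelling of the input among many candidates is the method of Goel, Kapralov and Khanna [GKK12] and Kapralov [Kap13] for matchings.
- Blueprints, random walks matched at their eventual maximum, and staggered starting times come from the resolution of semi-streaming matching by Assadi, Jiang and Xiang [AJX26a, AJX26b].
- Our coverage gadget is a stationary version of the construction in [FNSZ23], which resembles the triangular instance of [KVV90].
- Our labellings live on the short-code graph of Barak et al. [BGH+15].

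The new ingredients are a superpolynomially large family of labellings, its use in a reduction for coverage functions, and the two blueprints.

## 2 Preliminaries

The ground set $E$ has $n$ elements and is divided into $k$ *parts*. A set is independent if it contains at most one element of each part. Every element is a measurable subset of a space of finite measure, and $f(S)$ is the measure of the union of $S$. Thus $f$ is a weighted coverage function, and is monotone and submodular.

**The model.** The algorithm knows $E$, $f$ and the partition in advance. It has unlimited computation and free random bits. An unknown subset of $E$ arrives in some order, and the algorithm must output an independent set $S$ of elements that did arrive. It is an *$\alpha$-approximation* if $\mathbb E[f(S)]\ge\alpha\cdot\mathrm{OPT}$ on every stream, where $\mathrm{OPT}$ is the best value of such a set. Preemptive algorithms have unlimited memory. Lower bounds in this model also hold when $f$ is given by a value oracle.

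**Gaussian concentration.** We use the following standard fact. An $L$-Lipschitz function of a standard Gaussian vector deviates from its mean by more than $t$ with probability at most $2e^{-t^2/(2L^2)}$.

## 3 Techniques and Ideas

This section is informal.

**Hiding the optimum.** Parts and regions of the universe both carry hidden labels, which the stream reveals over time. An element is defined by a *guess* of the labels still to come. It covers regions whose guessed labels are unrelated to those of its part. If the guess is right, the optimum can use this freedom to cover almost the whole universe.

If the guess is wrong, the true future labels of the covered regions *agree* with those of the part. An algorithm that stores only wrong guesses is thus confined to groups of parts and regions with a common future.

**Superpolynomially many guesses.** The memory bound is essentially the number of possible guesses. If each element covered a single region, as an edge does in a matching, there could be only polynomially many useful guesses. We instead spread each element over a large neighbourhood in the short-code graph. We label vertices by random halfspaces. Steps in this graph point in so many directions that superpolynomially many halfspaces behave independently around every vertex.

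**Where the constants come from.** Each part is offered ever more valuable elements, until the offers stop at an unpredictable time. Within a group, taking $x$ times as many elements as the optimum covers only a fraction $x/(1+x)$ of a region. An algorithm that spends capacity $x(a)$ on offers of age $a$ then obtains
$$\int_0^\infty e^{-a}\frac{x(a)}{1+x(a)}\,da,\qquad\text{subject to}\quad\int_0^\infty x(a)\,da\le1 .$$
The maximum is $0.3316\ldots$. Spreading the capacity evenly over $[0,\beta]$ gives $\rho$. For preemption, we correlate the regions with the parts so that this even spread becomes optimal.

## 4 Reduction to Blueprints

Let $\omega=(\omega_1,\omega_2,\dots)$ be independent uniform *labels* in $\mathbb Z_\sigma$. There are rounds $t=0,\dots,P-1$, and $\omega_{\le t}$ is known in round $t$.

**Definition 4.1.** A *blueprint* has a finite set $I$ of part types and a finite set $U$ of region types, with the following data.

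- Each $i\in I$ has weights $w_{i,t}(\omega_{\le t})\ge0$ and an exit time $R_i(\omega)$.
- Each $u\in U$ has an exit time $T_u(\omega)$ and a price $q_u(\omega)\in[0,1]$.

Exit times lie in $\{0,\dots,P-1\}\cup\{\infty\}$. Exit times and prices are measurable, and may depend on all of $\omega$. We require, for every round $t$,
$$W_t:=\sum_i\mathbb E\big[w_{i,t}\mathbf 1(R_i=t)\big]\le1 .$$
The *value* of the blueprint is $\mathrm{Val}=\sum_tW_t\sum_u\mathbb P(T_u=t)$.

Three further quantities bound what an algorithm can obtain. Let $\varphi_u(z)=z/(1+z)$ if $T_u$ is constant, and $\varphi_u(z)=1-e^{-z}$ otherwise. Let $c_u(q)=\sup_{z\ge0}(\varphi_u(z)-qz)$. This equals $(1-\sqrt q)^2$ in the first case and $1-q+q\ln q$ in the second. Define
$$\mathrm{Reg}=\sum_u\mathbb E[c_u(q_u)].$$

The *offer* to type $i$ in round $t$ is
$$v_{i,t}(\omega)=w_{i,t}(\omega_{\le t})\sum_u\mathbb E_{\omega'}\big[\mathbf 1(T_u(\omega')=t)\;q_u(\omega'_{\le t}\,\omega_{>t})\big],$$
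where $\omega'$ is a fresh label sequence and $\omega'_{\le t}\,\omega_{>t}$ denotes concatenation.

An *online rule* for type $i$ accepts some of the rounds with $w_{i,t}>0$. Its decisions are adapted to a filtration $(\mathcal F_t)$ such that $\omega_{\le t}$ is $\mathcal F_t$-measurable and $\omega_{>t}$ is independent of $\mathcal F_t$. Let $\tau$ be the last accepted round, with $v_{i,\tau}=0$ if there is none. Define
$$\mathrm{Hind}=\sum_i\mathbb E\big[\max_tv_{i,t}\big],\qquad \mathrm{Onl}=\sum_i\sup_{\text{online rules}}\mathbb E[v_{i,\tau}].$$

**Theorem 4.2.** *For every blueprint and every $\varepsilon>0$ there are $c,C>0$ with the following property. For infinitely many $n$ there are a weighted coverage function on $n$ elements, a partition matroid of rank $k\le\exp((\log\log n)^C)$, and a random stream such that:*

1. *$\mathbb E[\mathrm{OPT}]\ge\mathrm{Val}-\varepsilon$;*
2. *every algorithm with $n^c$ bits has expected value at most $\mathrm{Reg}+\mathrm{Hind}+\varepsilon$;*
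3. *every preemptive algorithm has expected value at most $\mathrm{Reg}+\mathrm{Onl}+\varepsilon$.*

The proof combines a family of labellings with a coverage gadget.

### 4.1 Superpolynomially Many Labellings

In the next lemma, the kernel $K_d$ re-randomizes the $d$-th labelling and almost preserves all the others.

**Lemma 4.3.** *For all $\sigma\ge2$ and $\delta\in(0,1)$ there is an integer $p$ such that the following holds for all large $b$. Let $D=2^{2^{\lfloor b/2\rfloor}}$. There is a set $X$ of size $N\le2^{(b+1)^p}$ and, for each $d\in[D]$, a labelling $\lambda_d:X\to\mathbb Z_\sigma$, a set $X_d\subseteq X$ and a symmetric matrix $K_d\in\mathbb R_{\ge0}^{X\times X}$, such that:*

- **(L1)** *$\sum_{y:\lambda_d(y)=c}K_d(x,y)\le1/\sigma$ for all $x$ and $c$;*
- **(L2)** *$\sum_{x,y}K_d(x,y)\ge(1-\delta)N$ and $|X_d|\ge(1-\delta)N$;*
- **(L3)** *$\sum_{y:\lambda_{d'}(y)\ne\lambda_{d'}(x)}K_d(x,y)\le\delta$ whenever $d'\ne d$ and $x\in X_{d'}$.*

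*Proof.* Let $\eta=\delta/5$ and let $G$ be a standard normal variable. Split $\mathbb R$ into intervals $J_c$, $c\in\mathbb Z_\sigma$, each of Gaussian measure $1/\sigma$.

Choose $\nu>0$ and a compactly supported Lipschitz function $\chi:\mathbb R\to[0,1]$ with $\mathbb E\chi(G)\ge1-\eta$ that vanishes within distance $\nu$ of the endpoints of these intervals. Then choose $p\ge2$ so large that $\gamma=1-2^{1-p}$ satisfies
$$\mathbb P\big(|\gamma a+\sqrt{1-\gamma^2}\,G-a|>\nu/2\big)\le\eta\quad\text{for all }a\in\operatorname{supp}\chi.\tag{1}$$

*The graph.* Let $M=2^b$, and let $X$ be the set of polynomial functions $\mathbb F_2^b\to\mathbb F_2$ of degree at most $p$. View each as a unit vector in $\mathbb R^M$, by writing its values as $\pm1/\sqrt M$.

A step from $x$ to $y$ adds the indicator of a uniformly random affine subspace of codimension $p$. Let $A(x,y)$ be the transition matrix, which is symmetric. Every step has $\langle x,y\rangle=\gamma$, so $y-\gamma x$ is orthogonal to $x$.

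In a step, coordinate $\alpha$ is multiplied by a sign $s_\alpha$ of mean $\gamma$, and $\sum_\alpha(s_\alpha-\gamma)=0$. The affine group is 2-transitive, so distinct signs have covariance $-\operatorname{Var}(s_\alpha)/(M-1)$. Hence, for every $z\in\mathbb R^M$,
$$\mathbb E_y\langle z,y-\gamma x\rangle^2\le2\|z\|^2/M.\tag{2}$$
The coordinates of a uniform $x\in X$ are pairwise independent uniform signs, so also $\mathbb E_x\langle z,x\rangle^2=\|z\|^2/M$.

*The labellings.* Draw independent standard Gaussian vectors $g_1,\dots,g_D\in\mathbb R^M$, and write $g_d(x)=\langle g_d,x\rangle$. Set $\lambda_d(x)=c$ if $g_d(x)\in J_c$, and let $X_d=\{x:\chi(g_d(x))>0\}$.

Let $\mu(a,a')$ be the density of a $\gamma$-correlated standard Gaussian pair with respect to an independent pair. It is smooth, positive and symmetric. Define
$$\psi(a,a')=(1-\eta)\frac{\chi(a)\chi(a')}{\mu(a,a')},\qquad K_d(x,y)=A(x,y)\,\psi(g_d(x),g_d(y)).$$
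Both $\psi$ and $\psi(a,a')\mathbf 1(a'\in J_c)$ are bounded and Lipschitz, with constants independent of $b$.

*Concentration.* Fix $x$ and $d\ne d'$, and condition on $g_d(x)$ and $g_{d'}(x)$. Consider the average, over a step from $x$ to $y$, of an $L$-Lipschitz function of $(g_d(y),g_{d'}(y))$.

We have $g_d(y)=\gamma g_d(x)+\langle g_d,y-\gamma x\rangle$, and likewise for $d'$. By (2), the average is therefore an $L\sqrt{2/M}$-Lipschitz function of the components of $g_d,g_{d'}$ orthogonal to $x$. So it lies within $\eta/\sigma$ of its conditional mean, except with probability $e^{-\Omega(M)}$.

In the same way, the average of $\chi(g_d(x))$ over $x\in X$ is at least $1-2\eta$, except with probability $e^{-\Omega(M)}$. We use $O(ND^2)=e^{o(M)}$ such events below, so we may fix vectors for which they all hold.

*The three properties.* Given $g_d(x)=a$, the variable $g_d(y)$ has density $\mu(a,\cdot)$ with respect to the Gaussian measure. The sum in (L1) thus has conditional mean
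$$(1-\eta)\,\chi(a)\,\mathbb E[\chi(G)\mathbf 1(G\in J_c)]\le(1-\eta)/\sigma,$$
and (L1) follows.

Summing over $c$ shows that row $x$ of $K_d$ has sum at least $(1-\eta)^2\chi(g_d(x))-\eta$. The average row sum is then at least $(1-\eta)^2(1-2\eta)-\eta\ge1-\delta$. Also $|X_d|\ge(1-2\eta)N$. This proves (L2).

For (L3), let $\chi':\mathbb R\to[0,1]$ be Lipschitz, equal to $0$ on $[-\nu/2,\nu/2]$ and to $1$ outside $(-\nu,\nu)$. If $x\in X_{d'}$, a change of label forces $|g_{d'}(y)-g_{d'}(x)|\ge\nu$. So the sum in (L3) is at most
$$\sum_yA(x,y)\,\psi(g_d(x),g_d(y))\,\chi'\big(g_{d'}(y)-g_{d'}(x)\big).$$
By (1) and the independence of $g_d$ and $g_{d'}$, this has conditional mean at most $\eta$. It is therefore at most $2\eta$. ∎

### 4.2 A Coverage Gadget

Let $h\le1/2$ be the reciprocal of an integer, and let $m=h^{-2}$. A point of the probability space $\Omega$ consists of a uniform birth time $j_0\in[m]$ and uniform variables $\xi_{j,e}\in[0,1)$ for $j\in[m]$ and $e\in[D]$, all independent.

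Fix *secret indices* $e_1^*,\dots,e_m^*\in[D]$. A point is *alive* at step $j$ if $j_0\le j$ and $\xi_{j',e^*_{j'}}\ge h$ for all $j_0\le j'<j$. For an interval $J\subseteq[0,1)$, let
$$C(j,e,J)=\{\text{points alive at step }j\text{ with }\xi_{j,e}/h\in J\}.$$
This set depends only on the first $j-1$ secret indices. Its *load* is $|J|/m$.

**Lemma 4.4.**

1. *The sets $C(j,e_j^*,J)$ are disjoint for distinct $j$, and for disjoint $J$. For fixed $J$, their total measure over $j\in[m]$ is at least $(1-h)|J|$.*
2. *Take any finite family of sets $C(j,e,J)$, each with $e\ne e_j^*$. If its total load is $(1-h)z$, it leaves uncovered a measure of at least $\max\{e^{-z},\frac1{1+z}-h\}$.*

The proof is in Appendix A.1.

### 4.3 Proof of Theorem 4.2

Here $O(\cdot)$ hides constants that depend only on the blueprint.

**A finite horizon.** For any $\delta_0>0$, there is $Q\ge P$ such that each exit time agrees, except with probability $\delta_0$, with a function of $\omega_{\le Q}$. Replace the exit times by these functions, leaving constant ones unchanged. Scale the weights by $1-O(\delta_0)$ to restore $W_t\le1$.

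This changes $\mathrm{Val}$ by $O(\delta_0)$, and raises each offer by at most $O(\delta_0)$ pointwise. So we may assume that exit times depend only on $\omega_{\le Q}$. We keep the original functions $\varphi_u$. Now apply Lemma 4.3, with $\delta$ chosen so that $Q\delta$ is small.

**Keys.** A *key* is a sequence $\kappa=((d_1,o_1),\dots,(d_Q,o_Q))$ of pairs in $[D]\times\mathbb Z_\sigma$. For $x,y\in X^Q$, let
$$\omega^\kappa(x)=(\lambda_{d_l}(x_l)+o_l)_{l\le Q},\qquad K^\kappa(x,y)=\prod_{l\le Q}K_{d_l}(x_l,y_l).$$
By (L1), every $F\ge0$ on $\mathbb Z_\sigma^Q$ satisfies
$$\sum_yK^\kappa(x,y)F(\omega^\kappa(y))\le\mathbb E[F(\omega_{\le Q})].\tag{3}$$

**The instance.** The universe has one *region* for each $(u,y)\in U\times X^Q$. Each region is a copy of $\Omega^P$, with one factor per round, scaled to measure $N^{-Q}$. The parts are the triples $(i,x,j)\in I\times X^Q\times[m]$, so $k=|I|mN^Q$.

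Define the *share*
$$\pi_t^\kappa(i,x;u,y)=K^\kappa(x,y)\;w_{i,t}(\omega^\kappa(x))\;\mathbf 1\big(R_i(\omega^\kappa(x))=t\big)\;\mathbf 1\big(T_u(\omega^\kappa(y))=t\big).$$
By (3) and the symmetry of $K^\kappa$, the shares sum over $(i,x)$ to at most $W_t\le1$. For each $(t,\kappa,u,y)$, fix disjoint intervals $J_t^\kappa(i,x;u,y)\subseteq[0,1)$ with these lengths.

An element is specified by a part $(i,x,j)$, a round $t$, a key $\kappa$, indices $e_1,\dots,e_j\in[D]$ and a *tag* bit. In region $(u,y)$, it covers the points whose round-$t$ coordinate lies in
$$C\big(j,e_j,J_t^\kappa(i,x;u,y)\big),$$
where $e_1,\dots,e_{j-1}$ play the role of the secret indices. The tag does not affect what is covered.

**The stream.** Draw a key $\kappa^*$ and indices $e^*_{t,j}\in[D]$. For each pair of elements that differ only in their tag, draw one of the two tags. All draws are uniform and independent.

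The stream has phases $(t,j)$, in lexicographic order. Phase $(t,j)$ presents, in a fixed order and with the drawn tags, all round-$t$ elements of the parts $(i,x,j)$ such that
$$\kappa_{\le t}=\kappa^*_{\le t},\qquad(e_1,\dots,e_{j-1})=(e^*_{t,1},\dots,e^*_{t,j-1}),\qquad w_{i,t}(\omega^\kappa(x))>0 .$$

Write $\omega^*(x)=\omega^{\kappa^*}(x)$. For the analysis only, extend all these sequences by one common infinite tail of fresh uniform labels. Because of the offsets $o_l^*$, each $\omega^*(x)$ is then distributed exactly as $\omega$.

**Lemma 4.5.** *$\mathbb E[\mathrm{OPT}]\ge\mathrm{Val}-O(h+Q\delta)$.*

*Proof.* From each part $(i,x,j)$, take the element of round $t=R_i(\omega^*(x))$ with key $\kappa^*$ and $e_j=e^*_{t,j}$, if one arrives. Region $(u,y)$ is touched only in round $T_u(\omega^*(y))$. By Lemma 4.4(1), the value of this set is at least
$$(1-h)N^{-Q}\sum_{x,y}K^{\kappa^*}(x,y)\,F(\omega^*(x),\omega^*(y)),$$
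where
$$F(\omega,\omega')=\sum_{t,i,u}w_{i,t}(\omega)\,\mathbf 1(R_i(\omega)=t)\,\mathbf 1(T_u(\omega')=t).$$

In one coordinate, give $(x_l,y_l)$ weight $K_{d_l^*}(x_l,y_l)/N$ and average over the offset. By (L1), each pair of labels receives weight at most $\sigma^{-2}$. By (L2), the total weight is at least $1-\delta$.

The induced measure on pairs of label sequences is thus dominated by the uniform one, and has mass at least $1-Q\delta$. Finally, $F$ is bounded and has mean $\mathrm{Val}$ under the uniform measure. ∎

Call an element of phase $(t,j)$ *lucky* if $e_j=e^*_{t,j}$, or if $d_l=d_l^*$ for some $l>t$.

**Lemma 4.6.** *An algorithm with $s$ bits outputs a lucky element with probability at most $Pm(Q+1)s/D$. For a preemptive algorithm, the same holds with $s=k$.*

*Proof.* Fix the algorithm's random bits and a phase $(t,j)$. Condition on $\kappa^*_{\le t}$ and on the indices and tags of earlier phases. Each element of the phase is then lucky with probability at most $(Q+1)/D$, independently of the tags of the phase.

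The memory state $Z$ after the phase is a function of these tags. Let $\mathcal L(Z)$ be the set of elements of the phase, with tags ignored, that are output under some continuation of the stream.

Two tag vectors leading to the same state admit the same continuations. They must therefore agree on $\mathcal L(Z)$, since only elements that arrived may be output. Hence $\mathbb P(Z=z)\le2^{-|\mathcal L(z)|}$. So $\mathbb E|\mathcal L(Z)|$ is at most the entropy of $Z$, which is at most $s$.

For a preemptive algorithm, let $\mathcal L$ be the set of at most $k$ elements of the phase held when it ends.

In both cases $\mathcal L$ is independent of $\kappa^*_{>t}$ and $e^*_{t,j}$. It thus contains a lucky element with probability at most $(Q+1)s/D$. Sum over the $Pm$ phases. ∎

Call $x$ *safe* if $x_l\in X_{d^*_l}$ for all $l$. By (L2), at most a $Q\delta$ fraction of $X^Q$ is unsafe.

**Lemma 4.7.** *Let $S$ be an independent set of arrived elements, none of them lucky. Write $i(e),x(e),t(e)$ for the type, position and round of $e\in S$. Then*
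$$f(S)\le\frac1{N^Q}\sum_{u,y}c_u\big(q_u(\omega^*(y))\big)+\frac1{mN^Q}\sum_{e\in S}v_{i(e),t(e)}\big(\omega^*(x(e))\big)+O(h+Q\delta).$$

*Proof.* Let $(1-h)z$ be the total load of $S$ in region $(u,y)$. Apply Lemma 4.4(2) to each factor of $\Omega^P$. The factors are independent, and only one is used when $T_u$ is constant. So, for every $q\in[0,1]$, the covered fraction of the region is at most
$$\varphi_u(z)+h\le c_u(q)+qz+h.$$

Take $q=q_u(\omega^*(y))$ and sum over regions. An element of part $(i,x,j)$, with round $t$ and key $\kappa$, contributes $\frac1{(1-h)mN^Q}$ times
$$\sum_{u,y}\pi^\kappa_t(i,x;u,y)\,q_u(\omega^*(y))\le w_{i,t}(\omega^*(x))\sum_{u,y}K^\kappa(x,y)\,\mathbf 1\big(T_u(\omega^\kappa(y))=t\big)\,q_u(\omega^*(y)).$$
This quantity is always $O(1)$, so the unsafe positions contribute $O(Q\delta)$ in total.

Suppose that $x$ is safe. As the element is not lucky, (L3) applies in every coordinate $l>t$. So, apart from a set of $y$ of $K^\kappa(x,\cdot)$-mass at most $Q\delta$,
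$$\omega^*(y)=\omega^\kappa(y)_{\le t}\;\omega^*(x)_{>t}.$$
Substituting this and applying (3) bounds the right-hand side above by $v_{i,t}(\omega^*(x))+O(Q\delta)$. ∎

**Putting everything together.** The first sum in Lemma 4.7 has expectation $\mathrm{Reg}$. Each type has $mN^Q$ parts, so the second sum is bounded by a variable of expectation $\mathrm{Hind}$.

Now consider a preemptive algorithm. The element it finally holds in a part is the last one it accepted there. The rounds in which it accepts an element of part $(i,x,j)$ form an online rule for $\omega^*(x)$. Indeed, let $\mathcal F_t$ be generated by $\kappa^*_{\le t}$, all indices and tags, and the algorithm's random bits. So here the second sum is bounded by a variable of expectation at most $\mathrm{Onl}$.

Choose $\delta_0$, then $\delta$ and $h$, small enough, and let $b\to\infty$. We have $k=\exp(O(b^p))$ and $D\le n\le D^{Q+m+1}$ for large $b$. Thus $\log\log n=\Theta(b)$, which gives the bound on $k$.

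With $c=1/(2(Q+m+1))$, both $n^c$ and $k$ are at most $\sqrt D$. The probability in Lemma 4.6 then tends to zero, and $f\le|U|$ always. This proves Theorem 4.2. ∎

## 5 Hardness for Polynomial Memory

**Theorem 5.1.** *There are $c,C>0$ such that, for infinitely many $n$, there are a weighted coverage function on $n$ elements and a partition matroid of rank at most $\exp((\log\log n)^C)$ for which no randomized single-pass algorithm with $n^c$ bits is a $0.3317$-approximation.*

### 5.1 The Parts

Both of our blueprints use the same parts. Fix a large integer $g$, and set $r=1+1/g$ and $\sigma=2g+1$. Read $g$ of the labels as a step $+1$, and the others as a step $-1$. Let $H_t$ be the height of the resulting walk.

Then $r^{H_t}$ is a martingale and $H_t\to-\infty$. The *future rise* $a_t=\sup_{s\ge t}H_s-H_t$ depends only on $\omega_{>t}$, and
$$\mathbb P(a_t\ge j)=r^{-j}\qquad(j=0,1,2,\dots).$$

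A time $t\ge i$ is a *record for $i$* if $H_t>H_s$ for all $i\le s<t$. Its *level* is $l=H_t-H_i$. At a record, $a_i=l+a_t$.

Fix a large integer $L$, and let $\Gamma=L(1-1/r)$. The part types are $i=0,\dots,P-1$. Set $w_{i,t}=r^l/\Gamma$ if $t$ is a record for $i$ of level $l<L$, and $w_{i,t}=0$ otherwise. Let $R_i$ be the last record for $i$, or $\infty$ if that time is $P$ or later.

By shift invariance, $W_t$ is the expected weight of type $0$ at its last record, counted only if that record occurs by time $t$. So $W_t$ increases with $t$ towards
$$\sum_{l<L}\mathbb P(a_0=l)\,r^l/\Gamma=1 .$$

### 5.2 Proof of Theorem 5.1

Take region types $u=0,\dots,P-1$, with constant exit times $T_u=u$. Then $\mathrm{Val}=\sum_tW_t=P-o(P)$. For a constant $\zeta\in(0,1)$, set
$$q_u=\min\{1,\zeta r^{a_u}\}.$$

The price $q_t$ depends only on $\omega_{>t}$, so $v_{i,t}=w_{i,t}\,q_t$. If $a_i<L$, every offer to $i$ is at most $\zeta r^{a_i}/\Gamma$. Otherwise, which has probability $r^{-L}$, every offer is at most $r^L/\Gamma$. Therefore
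$$\mathrm{Hind}/P\le\zeta+1/\Gamma .$$

As $r\to1$, the variable $a_u\ln r$ converges in distribution to a standard exponential. Hence
$$\frac{\mathrm{Reg}}P\to\int_0^{\ln(1/\zeta)}e^{-a}\big(1-\sqrt\zeta\,e^{a/2}\big)^2da=1-\zeta-4\sqrt\zeta\,(1-\sqrt\zeta)+\zeta\ln\frac1\zeta .$$

Choose $g$, then $L$, then $P$ large. The ratio $(\mathrm{Reg}+\mathrm{Hind})/\mathrm{Val}$ is then at most
$$(1-2\sqrt\zeta)^2+\zeta\ln(1/\zeta)+o(1).$$
For $\zeta=0.18$, the two terms are below $0.02295$ and $0.30867$, so their sum is below $0.33162$. Theorem 4.2 completes the proof. ∎

## 6 A Tight Bound for Preemption

**Theorem 6.1.** *For every $\varepsilon>0$, no randomized preemptive algorithm is a $(\rho+\varepsilon)$-approximation for weighted coverage functions under partition matroids. Together with [CHJ+17], the optimal competitive ratio is $\rho$.*

We keep the parts of Section 5.1. Parts receive offers when the walk climbs, and regions will be offered when it falls.

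**Parameters.** Let $B=\lfloor\beta/\ln r\rfloor$ and $\varrho=r^{-B}$. Let $\theta$ be the least integer such that
$$r^\theta\ge\frac{r^B-1}{B(r-1)}.\tag{4}$$
The right-hand side is the mean of $r^0,\dots,r^{B-1}$, so $1\le\theta\le B-1$. As $r\to1$, we have $\varrho\to\rho$ and $r^\theta\to(\beta+1)/\beta$.

**The regions.** Type $u\in\{0,\dots,P-1\}$ has *visits* $t_0<t_1<\cdots$, starting with $t_0=u$. After visit $t_j$, wait until the walk is either $1$ below or $\theta$ above $H_{t_j}$. In the first case, that time is $t_{j+1}$. In the second case, $t_j$ was the last visit. Let $T_u$ be the last visit, or $\infty$ if that time is $P$ or later.

By the gambler's ruin formula, each visit is the last with probability
$$h_0=\frac{r-1}{r^{\theta+1}-1}.$$
So the index $\mathcal N$ of the last visit is geometric, and
$$\mathbb E[r^{-\mathcal N}]=\frac{h_0}{1-(1-h_0)/r}=r^{-\theta}.\tag{5}$$
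By shift invariance, $\sum_u\mathbb P(T_u=t)=\mathbb P(T_0\le t)$, which increases towards $1$. Hence $\mathrm{Val}=P-o(P)$.

**The prices.** Call a visit $t$ *good* if $a_t<B$. Set $q_u=r^{-K}$, where $K$ is the number of good visits of $u$. For $j'<j$, the definition of visits gives
$$a_{t_{j'}}\le\max\{\theta-1,\;a_{t_j}-(j-j')\}.\tag{6}$$
In particular, the good visits form an initial segment.

**Lemma 6.2.** *As $r\to1$, $\mathrm{Reg}/P\to\rho/(\beta+1)$.*

*Proof.* Visit $j$ exists and is good with probability $(1-h_0)^j(1-\varrho)$. So $K=0$ with probability $\varrho$, and otherwise $K$ is distributed as $1+\mathcal N$.

Since $h_0/\ln r\to\beta$, the variable $\mathcal N\ln r$ converges to an exponential $z$ of rate $\beta$. The limit is therefore
$$(1-\rho)\,\mathbb E[1-e^{-z}-ze^{-z}]=\frac{1-\rho}{(\beta+1)^2}.$$
Finally, $1-\rho=\rho(\beta+1)$. ∎

**The offers.** Let $K'_t$ be the number of good visits that follow a visit at time $t$. It depends only on $\omega_{>t}$. Define
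$$Y_t=r^{a_t-B+1},\qquad G_t=\begin{cases}r^{-K'_t}&\text{if }a_t<B,\\ Y_t&\text{otherwise.}\end{cases}$$

Suppose that $t$ is visit number $j$ of type $u$. We claim that $q_u\le r^{-j-1}G_t$.

- If $a_t<B$, then $K=j+1+K'_t$, and equality holds.
- If $a_t=B+j''$ with $j''\ge0$, then (6) gives $K\ge j-j''$, which is the claim.

Average this over $\omega'$ in the definition of the offer, and use (5) with shift invariance. Together with $q_u\le1$, we obtain
$$v_{i,t}\le w_{i,t}\min\{1,\;r^{-\theta-1}G_t\}.\tag{7}$$

Let $\Delta_t=G_t-Y_t$, which vanishes when $a_t\ge B$. The next lemma says that no online rule can profit from $\Delta_t$. Its proof is in Appendix A.2.

**Lemma 6.3.** *Let $\varsigma>t$ be a stopping time whose finite values are rounds that are records for $t$. Then $\mathbb E[\Delta_t\mathbf 1(\varsigma=\infty)\mid\mathcal F_t]\le0$.*

**Lemma 6.4.** *$\mathrm{Onl}/P\le r^{-\theta-B}\big((L+2B)(1-1/r)+1\big)/\Gamma$.*

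*Proof.* Fix a type $i$, and let
$$y=r^{-\theta-B+\min\{a_i,\,L+2B\}}/\Gamma .$$
Its expectation is the claimed bound. We first show that, whenever $w_{i,t}>0$,
$$v_{i,t}-y\le w_{i,t}\,r^{-\theta-1}\Delta_t.\tag{8}$$

If $a_i\le L+2B$, then $y=w_{i,t}r^{-\theta-1}Y_t$, and (8) follows from (7). Otherwise $a_t\ge B$, so $\Delta_t=0$. In that case $y\ge r^L/\Gamma\ge v_{i,t}$.

Now take an online rule, and let $\varsigma_t$ be its first acceptance after round $t$. Since $y\ge0$, inequality (8) gives
$$v_{i,\tau}\le y+\sum_t\mathbf 1(t\text{ is accepted})\,w_{i,t}\,r^{-\theta-1}\,\Delta_t\mathbf 1(\varsigma_t=\infty).$$
Acceptances occur only at records for $i$, and any such record after $t$ is also a record for $t$. By Lemma 6.3, every summand has nonpositive expectation. ∎

*Proof of Theorem 6.1.* As $L\to\infty$, the bound in Lemma 6.4 tends to $r^{-\theta-B}$. As $r\to1$, this tends to $\rho\beta/(\beta+1)$. Choosing $g$, then $L$, then $P$ large gives
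$$\frac{\mathrm{Reg}+\mathrm{Onl}}{\mathrm{Val}}\le\frac\rho{\beta+1}+\frac{\rho\beta}{\beta+1}+o(1)=\rho+o(1).$$
Apply Theorem 4.2. ∎

## References

- [AJX26a] S. Assadi, M. Jiang, M. Xiang. Semi-streaming matching in a single pass I: A new framework for lower bounds via blueprints. arXiv:2607.14644.
- [AJX26b] S. Assadi, M. Jiang, M. Xiang. Semi-streaming matching in a single pass II: Greedy is optimal. arXiv:2607.14656.
- [BFS15] N. Buchbinder, M. Feldman, R. Schwartz. Online submodular maximization with preemption. SODA 2015.
- [BGH+15] B. Barak, P. Gopalan, J. Håstad, R. Meka, P. Raghavendra, D. Steurer. Making the long code shorter. SIAM J. Comput., 2015.
- [BMKK14] A. Badanidiyuru, B. Mirzasoleiman, A. Karbasi, A. Krause. Streaming submodular maximization: Massive data summarization on the fly. KDD 2014.
- [CHJ+17] T-H. H. Chan, Z. Huang, S. H.-C. Jiang, N. Kang, Z. G. Tang. Online submodular maximization with free disposal: Randomization beats 1/4 for partition matroids. SODA 2017.
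- [CK15] A. Chakrabarti, S. Kale. Submodular maximization meets streaming: Matchings, matroids, and more. Math. Program., 2015.
- [DFL+25] P. Dütting, F. Fusco, S. Lattanzi, A. Norouzi-Fard, O. Svensson, M. Zadimoghaddam. The cost of consistency: Submodular maximization with constant recourse. arXiv:2412.02492.
- [DFL+26] P. Dütting, F. Fusco, S. Lattanzi, A. Norouzi-Fard, O. Svensson, M. Zadimoghaddam. A general framework for dynamic consistent submodular maximization. arXiv:2606.04946.
- [FLN+22] M. Feldman, P. Liu, A. Norouzi-Fard, O. Svensson, R. Zenklusen. Streaming submodular maximization under matroid constraints. ICALP 2022.
- [FNSZ22] M. Feldman, A. Norouzi-Fard, O. Svensson, R. Zenklusen. Submodular maximization subject to matroid intersection on the fly. arXiv:2204.05154.
- [FNSZ23] M. Feldman, A. Norouzi-Fard, O. Svensson, R. Zenklusen. The one-way communication complexity of submodular maximization with applications to streaming and robustness. J. ACM, 2023.
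- [FZT26] S. Fu, Q. Zhang, D. Tao. A sharp barrier of consistent submodular maximization. arXiv:2609.09986.
- [GKK12] A. Goel, M. Kapralov, S. Khanna. On the communication and streaming complexity of maximum bipartite matching. SODA 2012.
- [HKMY20] C.-C. Huang, N. Kakimura, S. Mauras, Y. Yoshida. Approximability of monotone submodular function maximization under cardinality and matroid constraints in the streaming model. arXiv:2002.05477.
- [HMM26] M. Hajiaghayi, D. Mittal, M. Monemizadeh. Near-optimal streaming submodular maximization over matroids. arXiv:2612.11684.
- [Kap13] M. Kapralov. Better bounds for matchings in the streaming model. SODA 2013.
- [KVV90] R. Karp, U. Vazirani, V. Vazirani. An optimal algorithm for on-line bipartite matching. STOC 1990.

## A Appendix

### A.1 Missing Proof of Section 4

*Proof of Lemma 4.4.* (1) A point of $C(j,e_j^*,J)$ is not alive after step $j$, which gives disjointness. A point is alive at step $j$ with probability $(1-(1-h)^j)/(mh)$. The total measure is therefore
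$$\frac{|J|}m\sum_{j\le m}\big(1-(1-h)^j\big)\ge|J|\Big(1-\frac1{mh}\Big)=(1-h)|J|.$$

(2) Let $z_j$ be $h$ times the total length of the intervals used at step $j$. Then $\sum_jz_j=hm(1-h)z$.

Continue the process beyond step $m$ with fictitious trials, and set $z_j=0$ there. Let $\Lambda\ge1$ be the number of steps for which a point is alive. It is independent of $j_0$, and $\mathbb P(\Lambda>l)=(1-h)^l$ for integers $l\ge0$.

Condition on $j_0$ and on the variables $\xi_{j,e^*_j}$. The other variables remain independent. At a step where the point is alive, the sets with a given pair $(j,e)$ cover it with some probability $p\le h$, and $1-p\ge e^{-p/(1-h)}$. So the point is uncovered with probability at least
$$\exp\Big(-\frac1{1-h}\sum_{j_0\le j<j_0+\Lambda}z_j\Big).$$

Given $\Lambda$, the sum has mean at most $\Lambda h(1-h)z$ over $j_0$. By Jensen's inequality, the uncovered measure is at least $\mathbb E[e^{-h\Lambda z}]$. Since $\mathbb E[h\Lambda]=1$, a second application gives the bound $e^{-z}$.

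Moreover, $h\Lambda$ is stochastically dominated by $h$ plus a standard exponential. Hence
$$\mathbb E[e^{-h\Lambda z}]\ge\frac{e^{-hz}}{1+z}\ge\frac1{1+z}-h.\qquad∎$$

### A.2 Missing Proof of Section 6

*Proof of Lemma 6.3.* By shifting time and height, assume $t=0$ and $H_0=0$. We drop the subscript $t$, and follow the visits that start at time $0$. Set
$$\eta=B(r-1)\varrho-(1-\varrho)r^{-\theta},$$
which is nonnegative by (4). We claim that, at every record $s$ of level $l$,
$$\mathbb E[\Delta\mid\mathcal F_s]\ge-\eta\,r^l,\qquad\text{with equality at }s=0.\tag{9}$$
Given this, optional stopping for $r^{H_s}$ finishes the proof:
$$\mathbb E[\Delta\mathbf 1(\varsigma=\infty)]=-\eta-\mathbb E[\Delta\mathbf 1(\varsigma<\infty)]\le-\eta+\eta\,\mathbb E[r^{H_\varsigma}\mathbf 1(\varsigma<\infty)]\le0 .$$

If $l\ge B$, then $\Delta=0$ and (9) holds. So let $l<B$, condition on $\mathcal F_s$, and put $p=r^{l-B}$. Then $\mathbb P(a<B)=1-p$. Summing over the $B-l$ possible values of $a$ below $B$ gives
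$$\mathbb E[Y\mathbf 1(a<B)]=(B-l)(r-1)p .$$

The good visits form an initial segment, so $\mathbb E[G\mathbf 1(a<B)]=1-p-\Phi$, where
$$\Phi=\sum_{j\ge1}(r-1)r^{-j}\;\mathbb P(\text{visit }j\text{ exists and is good}).$$

Suppose that visits $1,\dots,\mu$ have occurred by time $s$. Visit $j\le\mu$ took place at height $-j$, so it is good with probability $\max\{0,1-pr^j\}$. We use the identity
$$\sum_{j=1}^{\mu'}(r-1)r^{-j}(1-pr^j)=1-r^{-\mu'}-\mu'(r-1)p.\tag{10}$$

*Case I: visit $\mu$ is already known to be the last.* Only indices $j\le B-l-1$ contribute. By (10) with $\mu'=B-l-1$,
$$\Phi\le1-p-(B-l)(r-1)p.$$
So $\mathbb E[\Delta]\ge0$.

*Case II: further visits are possible.* Then $l+\mu<\theta$, so (10) with $\mu'=\mu$ is the contribution of the past visits. Visit $\mu+1$ occurs with probability $(r^\theta-r^{l+\mu})/(r^\theta-r^{-1})$.

Each future visit is good with probability $1-\varrho$, and is followed by another with probability $1-h_0$. The future visits thus contribute
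$$\frac{r^\theta-r^{l+\mu}}{r^\theta-r^{-1}}\cdot(1-\varrho)\,r^{-\mu}\cdot\frac{1-1/r}{1-(1-h_0)/r}=(1-\varrho)\big(r^{-\mu}-r^{l-\theta}\big).$$

Add the two contributions, and substitute $(1-\varrho)r^{l-\theta}=B(r-1)p-\eta r^l$. This gives
$$\mathbb E[\Delta]=p\Big(r^{-(l+\mu)}-1+(l+\mu)(r-1)\Big)-\eta\,r^l .$$
The bracket is nonnegative by Bernoulli's inequality, and it vanishes when $l=\mu=0$. This proves (9). ∎
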